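\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sF}{\mathscr F}
\newcommand{\df}[1]{{\bf #1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\Gram}{Gram}

\title{Convex Realizations of Free Semialgebraic Domains}
\author{Claude}
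\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A matrix inequality in $g$ matrix unknowns defines a domain in $\C^{gn^2}$ for each matrix size $n$. Suppose these domains are bounded. This paper shows that if infinitely many of them are biholomorphic to convex domains, then one free rational change of variables converts the inequality to a linear matrix inequality at all sizes at once. The biholomorphisms in the hypothesis are ordinary holomorphic maps. They need not be free, equivariant, regular at the boundary, or related to one another.

For large $n$ all such biholomorphisms are determined. Each is the composition of the free change of variables with a convexotonic map and an affine map. In particular, every biholomorphism from a high level of a bounded free spectrahedron onto any convex domain is convexotonic up to an affine map. This is a counterpart of the Mok--Tsai rigidity theorem for domains that need not be homogeneous. The convexotonic conjecture of Augat, Helton, Klep and McCullough follows as a special case.
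\end{abstract}

\maketitle

\section{Introduction}
Write $M_n$ for the complex $n\times n$ matrices. For tuples $A\in M_d^g$ and $X\in M_n^g$, let
\[
 \La_A(X)=\sum_{j=1}^g A_j\otimes X_j,\qquad L_A(X)=I+\La_A(X)+\La_A(X)^*.
\]
The condition $L_A(X)\succ0$ is a \df{linear matrix inequality} (LMI). Its solution sets
\[
 \cP_A(n)=\{X\in M_n^g: L_A(X)\succ0\}
\]
are convex, and they are the \df{levels} of the (open) \df{free spectrahedron} $\cP_A$.

Many problems of linear systems theory lead to polynomial matrix inequalities whose form does not depend on the size of the unknowns \cite{dOHMP09}. Helton and McCullough proved that, under a boundedness hypothesis, such an inequality is convex at all sizes only if it is equivalent to an LMI \cite{HM12}. For the others one looks for a change of variables. This raises the two questions behind \cite{AHKM18}: which inequalities can be made convex, and in how many ways?

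Work on these questions has concerned \emph{free} changes of variables, which act on all sizes coherently. Augat, Helton, Klep and McCullough conjectured that free bianalytic maps between bounded free spectrahedra are convexotonic up to affine maps, and they proved this generically \cite{AHKM18}. Maps from spectraballs are classified in \cite{HKMV20}, and Reinhardt cases are treated in \cite{McC21,BM23}. Proper rational maps into free spectrahedra are related to plurisubharmonicity in \cite{DHKMV20}. Free maps form a tiny subset of the holomorphic maps of $M_n^g$. So the possibility remained that an inequality with no free convexification could still be convexified one size at a time. We show that this does not happen. At large sizes, convexity of the image alone forces a holomorphic change of variables to be rational and to have an explicit algebraic form.

In several complex variables it is notoriously hard to recognize the domains that are biholomorphic to convex ones; see \cite{NPZ08,Zim17} for obstructions. The closest precedent for our results is the theorem of Mok and Tsai \cite{MT92}. Up to automorphisms and affine maps, the only biholomorphisms of an irreducible bounded symmetric domain of rank at least two onto a convex domain are the Harish-Chandra realization and its Cayley transforms. An earlier theorem of Suffridge \cite{Suf70} says that convex maps of the polydisc split into functions of one variable. The domains considered here are in general far from homogeneous. Large matrix size takes the place of higher rank.

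Subsection \ref{ss:basic} fixes terminology. The main theorem is stated in Subsection \ref{ss:main} and specialized to free spectrahedra in Subsection \ref{ss:spec}. Subsection \ref{ss:find} gives a formula for the change of variables.

\subsection{Basic definitions}\label{ss:basic}

\subsubsection{Free semialgebraic domains}
Let $P$ be a hermitian matrix-valued polynomial in the freely noncommuting variables $x=(x_1,\dots,x_g)$ and their adjoints, with $P(0)\succ0$. Let $\Om(n)$ be the connected component of $0$ in $\{X\in M_n^g:P(X,X^*)\succ0\}$. The sequence $\Om=(\Om(n))_n$ is a \df{free semialgebraic domain}. It is closed under direct sums and unitary similarity. It is \df{bounded} if each $\Om(n)$ is bounded.

\subsubsection{Convex realizations and free maps}
A \df{convex realization} of a domain in $\C^\nu$ is a biholomorphism $f$ onto a convex domain in $\C^\nu$, which may be unbounded. It is \df{normalized} if $f(0)=0$ and $f'(0)=I$. This can be arranged by an affine map of the range.

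A \df{free map} is a sequence of holomorphic maps $\varphi$, one on each level, such that $X\Gamma=\Gamma X'$ implies $\varphi(X)\Gamma=\Gamma\varphi(X')$ \cite{KVV14}. It is \df{bianalytic} if it has a free inverse. It is \df{rational} if its coordinates are built from $x$ by sums, products and inverses defined at $0$.

\subsubsection{Convexotonic maps}
An associative product on $\C^\nu$ has structure matrices $\Xi_j$, defined by $e_k\cdot e_j=\sum_s(\Xi_j)_{k,s}e_s$. The associated \df{convexotonic map} \cite{AHKM18} is, in row form,
\[
 p(x)=x(I-\La_\Xi(x))^{-1}.
\]
It is birational. On $\C^\nu$ itself, $p(z)=z+z\cdot z+z\cdot z\cdot z+\cdots$ near $0$.

\subsection{Convex realizations of free semialgebraic domains}\label{ss:main}

\begin{theorem}\label{thm:main}
For a bounded free semialgebraic domain $\Om$, the following are equivalent.
\begin{enumerate}[\rm(i)]
\item $\Om(n)$ is biholomorphic to a convex domain for infinitely many $n$.
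\item $\Om(n)$ is biholomorphic to a convex domain for every $n$.
\item There is a free rational map $\varphi$ that is bianalytic from $\Om$ onto a free spectrahedron $\cP_B$.
\end{enumerate}
In this case $\varphi$ and an integer $n_0$ can be chosen so that, for $n\ge n_0$, every normalized convex realization of $\Om(n)$ has the form
\[
 f=p\circ\varphi,
\]
where $p$ is the convexotonic map of an associative product on $\C^{gn^2}$. In particular $f$ is rational. Its image is the solution set of an LMI.
\end{theorem}

\begin{proof} See Subsection \ref{ss:proofmain}. \end{proof}

Thus for each $\Om$ a single sufficiently large size decides whether a dimension-free convexification exists. We do not estimate that size. Small sizes behave differently, as the example in Section \ref{sec:example} shows.

\subsection{Convex realizations of free spectrahedra}\label{ss:spec}
A tuple $A$ is \df{minimal} if no proper direct summand of $A$ defines the same free spectrahedron. Every free spectrahedron bounded as above has a minimal defining tuple.

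\begin{theorem}\label{thm:spec}
Suppose $A\in M_d^g$ is minimal and $\cP_A$ is bounded. There is an $n_0$ such that, for $n\ge n_0$, the normalized convex realizations of $\cP_A(n)$ are exactly the maps $f$ given by
\begin{equation}\label{eq:specf}
 \La_A(f(X))=\La_A(X)\big(I-(U-I)\La_A(X)\big)^{-1},
\end{equation}
where $U\in M_d\otimes M_n$ is a contraction satisfying
\begin{equation}\label{eq:module}
 \La_A(H)(U-I)\La_A(K)\in\La_A(M_n^g)\qquad\text{for all }H,K\in M_n^g.
\end{equation}
The map $f$ is convexotonic for the product on $M_n^g$ defined by \eqref{eq:module}. Its image is
\[
 \big\{z\in M_n^g:\ (I+U\La_A(z))^*(I+U\La_A(z))\succ\La_A(z)^*\La_A(z)\big\}.
\]
\end{theorem}

\begin{proof} See Subsection \ref{ss:proofspec}. \end{proof}

In particular, every holomorphic automorphism of $\cP_A(n)$ is birational for large $n$. Applied to free maps, Theorem \ref{thm:spec} gives the classification conjectured in \cite{AHKM18}, with no genericity or boundary hypotheses.

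\begin{cor}\label{cor:free}
Suppose $A\in M_d^g$ is minimal, $\cP_A$ is bounded, and $f:\cP_A\to\cP_B$ is a normalized free bianalytic map. Let $\hat A=A\oplus0_d$. There are a unitary $\hat U\in M_{2d}$ and a tuple $\Xi\in M_g^g$ such that
\[
 \hat A_k(\hat U-I)\hat A_j=\sum_s(\Xi_j)_{k,s}\hat A_s,\qquad
 f(x)=x(I-\La_\Xi(x))^{-1},\qquad \cP_B=\cP_{\hat U\hat A}.
\]
\end{cor}

\begin{proof} See Subsection \ref{ss:proofspec}. \end{proof}

\subsection{Finding the change of variables}\label{ss:find}
Under condition (i) of Theorem \ref{thm:main}, Section \ref{sec:model} builds a matrix-valued free rational function
\begin{equation}\label{eq:deltaseries}
 \delta(x)=\sum_jF_jx_j+\sum_{j,k}F_{jk}x_jx_k+\cdots
\end{equation}
from the irredundant blocks of a linearization of $P$. Once $\delta$ is known, the change of variables is obtained from one semidefinite feasibility problem.

\begin{theorem}\label{thm:find}
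Suppose the conditions of Theorem \ref{thm:main} hold. Then $F_1,\dots,F_g$ are linearly independent, and there is a constant matrix $c_0$ with
\begin{equation}\label{eq:sdp}
 \|c_0\|\le1,\qquad F_jc_0F_k-F_{jk}\in\Span\{F_1,\dots,F_g\}\quad(1\le j,k\le g).
\end{equation}
For any such $c_0$, the conclusions of Theorem \ref{thm:main} hold with
\begin{equation}\label{eq:phiB}
 \La_F(\varphi)=\delta(I+c_0\delta)^{-1},\qquad
 B_j=\begin{pmatrix}-c_0F_j&0\\(I-c_0^*c_0)^{1/2}F_j&0\end{pmatrix}.
\end{equation}
\end{theorem}

\begin{proof} See Subsection \ref{ss:proofmain}. \end{proof}

\subsection{Readers guide}
Section \ref{sec:model} constructs $\delta$. It relies on the irreducibility theorem of Helton, Klep and Vol\v ci\v c \cite{HKV18} and adapts a Hessian computation from \cite{DHKMV20}. Section \ref{sec:boundary} studies the Hessian of $\delta$ in the affine coordinates supplied by a convex realization. A rescaling argument shows that parts of this Hessian vanish at the boundary, and these identities are then continued to the interior. The use of holomorphic boundary faces and of a boundary uniqueness theorem comes from \cite{MT92}, and the use of the complexified boundary from \cite{Web77}. Section \ref{sec:cayley} factors the Hessian and integrates the resulting Riccati equation. Section \ref{sec:proofs} removes the dependence on the matrix size and proves the theorems above. Section \ref{sec:example} contains an example.

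\section{A Contractive Defining Function}\label{sec:model}
From here through Subsection \ref{ss:proofmain}, $\Om$ is a bounded free semialgebraic domain. We call $n$ \df{convexifiable} if $\Om(n)$ has a convex realization, and we assume that infinitely many $n$ are convexifiable. The word \emph{large} refers to a threshold depending only on $\Om$. We write $\nu=gn^2$ and identify a constant matrix $T$ with $T\otimes I_n$.

The \df{components} of $v=\sum e_i\otimes v_i\in\C^k\otimes\C^n$ are the vectors $v_i$. We call $v$ \df{full} if they are linearly independent, and similarly for row vectors. If $v$ is full and the ranges of matrices $E_1,\dots,E_g$ span their target space, then $H\mapsto\La_E(H)v$ is onto, since the vectors $H_jv_i$ can be prescribed at will.

\subsection{Hermitian pencils}
A monic linear pencil is \df{irreducible} if its coefficients generate the full matrix algebra. We use two published results.

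\begin{theorem}\label{thm:cited}
Let $L$ and $L'$ be irreducible monic pencils.
\begin{enumerate}[\rm(1)]
\item {\rm\cite[Section 3]{HKV18}} For all sufficiently large $n$, the determinant of $L$ on tuples of $n\times n$ matrices is an irreducible polynomial.
\item {\rm\cite[Theorem 3.11]{KV17}} If $\det L$ and $\det L'$ have the same zeros at every size, then $L$ and $L'$ are similar.
\end{enumerate}
\end{theorem}

Replace $x^*$ by independent variables $y$. Higman's linearization (see \cite[Section 4]{HKV18}) turns $P(0)^{-1}P(x,y)$ into a monic pencil with the same determinant. Put this pencil in block triangular form, and discard diagonal blocks for as long as this leaves $\Om$ unchanged. We obtain finitely many irreducible monic pencils $L_i(x,y)$ such that, for every $n$, the set $\Om(n)$ is the component of $0$ in
\[
 \Big\{X\in M_n^g:\ \prod_i\det L_i(X,X^*)\ne0\Big\},
\]
and no proper subfamily has this property.

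Deleting $L_i$ enlarges some level. That level therefore has a boundary point at which $\det L_i$ is the only factor that vanishes. Adding a zero direct summand gives such a point at every larger level.

\begin{lemma}\label{lem:thick}
If $n$ is convexifiable, then $\partial\Om(n)$ has real dimension $2\nu-1$ near each of its points.
\end{lemma}

\begin{proof}
Let $f:\Om(n)\to\cC$ be a convex realization. Since $f^{-1}$ is bounded, $\cC$ contains no complex line. So after an affine change we may assume that each coordinate of $f$ has positive real part.

Suppose a ball $\mathcal O$ centered at $X\in\partial\Om(n)$ meets the semialgebraic set $\partial\Om(n)$ in dimension at most $2\nu-2$. Then $\mathcal O\setminus\partial\Om(n)$ is connected, so it lies in $\Om(n)$. Closed sets of zero $(2\nu-1)$-dimensional Hausdorff measure are removable for bounded holomorphic functions \cite[Appendix]{Chi89}. Using a Cayley transform in each coordinate, we see that $f$ extends holomorphically to $\mathcal O$, with values in $\overline{\cC}$. The minimum principle, applied to supporting functionals of $\cC$, gives $f(X)\in\cC$. By continuity $X=f^{-1}(f(X))\in\Om(n)$, a contradiction.
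\end{proof}

Until the end of Section \ref{sec:cayley}, fix one pencil $L=L_i$, of size $d$. Let
\[
 \cZ_n=\{(X,Y)\in M_n^g\times M_n^g:\det L(X,Y)=0\}.
\]
Let $\Sigma_n$ be the set of $X\in\partial\Om(n)$ at which $\det L$ is the only vanishing factor. For large convexifiable $n$, the set $\Sigma_n$ has dimension $2\nu-1$ by Lemma \ref{lem:thick}. Since $\{Y=X^*\}$ is a real form of $\C^{2\nu}$ and $\cZ_n$ is irreducible,
\begin{equation}\label{eq:dense}
 \{(X,X^*):X\in\Sigma_n\}\ \text{ is Zariski dense in }\cZ_n.
\end{equation}

\begin{lemma}\label{lem:herm}
There are an invertible hermitian $S\in M_d$ and a tuple $A\in M_d^g$ such that
\[
 SL(x,y)=S+\La_A(x)+\La_{A^*}(y).
\]
\end{lemma}

\begin{proof}
Let $L^\dagger$ be the irreducible pencil with $L^\dagger(X,X^*)=L(X,X^*)^*$. By \eqref{eq:dense} and Theorem \ref{thm:cited}(1), $\det L$ and $\det L^\dagger$ have the same zeros at infinitely many sizes. Adding zero summands shows that they have the same zeros at all sizes. By Theorem \ref{thm:cited}(2), $SL=L^\dagger S$ for some invertible $S$. Taking adjoints gives $S^*L=L^\dagger S^*$. So $S^*$ is a scalar multiple of $S$ by Schur's lemma, and we may rescale to get $S=S^*$. Then $(SL)^\dagger=SL$.
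\end{proof}

Let $\iota:\C^{d_1}\to\C^d$ and $\iota_*:\C^{d_2}\to\C^d$ be isometries onto the span of the ranges of the $A_j$ and of the $A_j^*$, respectively. Write $A_j=\iota E_j\iota_*^*$. The ranges of the $E_j$ span $\C^{d_1}$ and those of the $E_j^*$ span $\C^{d_2}$. Put
\[
 \lambda=\La_E,\quad \lambda_*=\La_{E^*},\quad
 G=\iota_*^*S^{-1}\iota,\quad R=\iota^*S^{-1}\iota,\quad R_*=\iota_*^*S^{-1}\iota_*,
\]
and
\[
 N(x)=R\lambda(x)(I+G\lambda(x))^{-1}R_*-G^*,\qquad M(x,y)=I-\lambda_*(y)N(x).
\]
The identity $\det(I+TT')=\det(I+T'T)$ and a Schur complement give
\begin{equation}\label{eq:det}
 \det L(X,Y)=\det\begin{pmatrix}I+G\lambda(X)&R_*\lambda_*(Y)\\R\lambda(X)&I+G^*\lambda_*(Y)\end{pmatrix}
 =\det(I+G\lambda(X))\,\det M(X,Y).
\end{equation}
Replacing $A$ by $A^*$ and taking adjoints interchanges the roles of rows and columns in these objects. This is the symmetry we appeal to below.

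\begin{lemma}\label{lem:irr}
Let $N_\omega$ denote the coefficient of the word $\omega$ in $N$.
\begin{enumerate}[\rm(1)]
\item The matrices $E_j^*N_\omega$ have no nontrivial common invariant subspace.
\item Each of $N$ and $(I+G\lambda)^{-1}R_*$ has rows that are linearly independent over $\C$.
\item Each of $N$ and $R(I+\lambda G)^{-1}$ has columns that are linearly independent over $\C$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a subspace $\cU$ write $E\cU=\sum_jE_j\cU$. Let $\cU_0\ne0$ be invariant under all $E_j^*N_\omega$. Let $\cU$ be the smallest subspace that contains $R_*\cU_0$ and is invariant under the $GE_j$. Let
\[
 \cW=RE\cU+G^*\cU_0=\sum_\omega N_\omega\cU_0,
\]
so that $E^*\cW\subseteq\cU_0$. The nonzero subspace $\mathcal K=S^{-1}(\iota E\cU+\iota_*\cU_0)$ satisfies $\iota_*^*\mathcal K=\cU$ and $\iota^*\mathcal K=\cW$. Hence it is invariant under the coefficients $S^{-1}A_j$ and $S^{-1}A_j^*$ of $L$, and so $\mathcal K=\C^d$. Thus $\cU=\C^{d_2}$, $\cW=\C^{d_1}$ and $\cU_0\supseteq E^*\cW=\C^{d_2}$. This proves (1).

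For $\cU_0=\C^{d_2}$, the spaces $\cU$ and $\cW$ are spanned by the ranges of the coefficients of $(I+G\lambda)^{-1}R_*$ and of $N$, respectively. This proves (2), and (3) follows by symmetry.
\end{proof}

\subsection{Generic vectors}
Let $\cE_1$ be the span of $1$, the variables $x_j$ and the entries of $\lambda(I+G\lambda)^{-1}$. Let $\cE$ be the span of all products of two elements of $\cE_1$. This is a finite-dimensional space of free rational functions. It contains the entries of $N$, $(I+G\lambda)^{-1}$ and $(I+\lambda G)^{-1}$. Set
\[
 \kappa_0=2gd^2+d^2,\qquad \kappa=\kappa_0+d\dim\cE+2.
\]

Suppose $I+G\lambda(X)$ is invertible. A vector $v\in\C^k\otimes\C^n$ is \df{$X$-generic} if $r(X)v\ne0$ for every nonzero row $r\in\cE^{1\times k}$. Generic row vectors are defined symmetrically. If $v$ is $X$-generic and a matrix $T$ over $\cE$ has linearly independent rows, then $T(X)v$ is full.

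The tuple $X$ is \df{ample} if $\rank e(X)\ge\kappa$ for every nonzero $e\in\cE$. Genericity and ampleness are Zariski open conditions, because projective spaces are complete. Ample tuples exist at every large size: take $\kappa$ copies of a tuple at which evaluation is injective on $\cE$, and add a zero summand.

\begin{lemma}\label{lem:codim}
Suppose $X$ is ample, $k\le d$, and $\cU\subseteq\C^k\otimes\C^n$ is a subspace of codimension at most $\kappa_0$. Then the vectors in $\cU$ that are not $X$-generic form an algebraic subset of codimension at least $2$ in $\cU$. The same holds for row vectors.
\end{lemma}

\begin{proof}
The nongeneric vectors form the union of the spaces $\ker r(X)$, as $r$ ranges over a projective space of dimension less than $d\dim\cE$. Each of these kernels has codimension at least $\kappa$.
\end{proof}

A point $(X,Y)\in\cZ_n$ is \df{regular} if
\begin{enumerate}[\rm(a)]
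\item $I+G\lambda(X)$ and $I+G^*\lambda_*(Y)$ are invertible and $X$ is ample;
\item the derivative of $\det L$ with respect to $Y$ is nonzero; and
\item the nonzero vector $s$ and row vector $t$ satisfying
\begin{equation}\label{eq:st}
 s=\lambda_*(Y)N(X)s,\qquad t=tN(X)\lambda_*(Y)
\end{equation}
are $X$-generic.
\end{enumerate}
By (b) and \eqref{eq:det}, $M(X,Y)$ has corank one, so $s$ and $t$ are unique up to scalars.

\begin{prop}\label{prop:regular}
For large $n$, the regular points form a nonempty Zariski open subset of $\cZ_n$.
\end{prop}

\begin{proof}
The polynomial $\det L$ is irreducible, and by Lemma \ref{lem:herm} it depends on both $X$ and $Y$. Hence (a) and (b) hold on a dense open subset of $\cZ_n$. By irreducibility and symmetry, it remains to find one point at which $M$ is defined and has corank one, and $s$ is $X$-generic.

Fix a point $(X'',Y'')$ of some size $m$ satisfying (a) and (b), with kernel vector $s''$. Since $N(X'')s''\ne0$, there is a tuple $H$ of $1\times m$ matrices with $\xi=\lambda_*(H)N(X'')s''\ne0$ in $\C^{d_2}$. For $r\in\cE^{1\times d_2}$, the coefficients of the power series $r(x)M(x,y)^{-1}\xi$ are
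\[
 r_{\omega_0}E_{j_1}^*N_{\omega_1}\cdots E_{j_k}^*N_{\omega_k}\xi\qquad(k\ge0).
\]
By Lemma \ref{lem:irr}(1), this series is nonzero whenever $r\ne0$.

Let $(X',Y')$ be the nilpotent tuple of left shifts on the span of the words in $x,y$ of length at most $l$, and let $e$ be the empty word. Evaluating a series at $(X',Y')$ and applying it to $e$ truncates the series. As $\cE$ is finite-dimensional, we can choose $l$ so that $r(X')M(X',Y')^{-1}(\xi\otimes e)\ne0$ for all $r\neq0$. At the point
\[
 X=\begin{pmatrix}X'&0\\0&X''\end{pmatrix},\qquad Y=\begin{pmatrix}Y'&eH\\0&Y''\end{pmatrix},
\]
the kernel of $M(X,Y)$ is spanned by $s=\big(M(X',Y')^{-1}(\xi\otimes e),\,s''\big)$, which is $X$-generic. Zero summands give such points at all larger sizes.
\end{proof}

Call $X\in\Sigma_n$ a \df{regular boundary point} if $(X,X^*)$ is regular. By \eqref{eq:dense}, such points exist for every large convexifiable $n$. The real function $\det L(X,X^*)$ is positive on $\Om(n)$ and has nonzero gradient at a regular boundary point. Near such a point, $\Om(n)$ is therefore the smoothly bounded set $\{\det L>0\}$.

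\subsection{The function $\delta$}
The positivity condition in the next proposition, and the off-diagonal directions used to detect it, appear in \cite{DHKMV20} for plurisubharmonic rational functions.

\begin{prop}\label{prop:levi}
After replacing $(S,A)$ by $(-S,-A)$ if necessary, $R\succeq0$ and $R_*\succeq0$.
\end{prop}

\begin{proof}
Let $m<n$ be large and convexifiable, and let $X\in\Sigma_m$ be a regular boundary point. Let $v$ be a unit vector spanning $\ker L(X,X^*)$. Applying $\iota_*^*$ and $\iota^*$ to $Lv=0$ shows that $s=\lambda_*(X^*)\iota^*v$ is a nonzero solution of \eqref{eq:st}, and that
\[
 v_1:=\iota_*^*v=-(I+G\lambda(X))^{-1}R_*s,\qquad v_2:=\iota^*v=N(X)s.
\]
By Lemma \ref{lem:irr}(2), $v_1$ and $v_2$ are full.

Near $X\oplus0\in\partial\Om(n)$, the hermitian matrix $SL$ has one simple eigenvalue $\varrho$ close to zero, and $d\varrho\ne0$. Choose the sign of $(S,A)$ so that $\Om(n)=\{\varrho>0\}$ there. For $\zeta\in\C$ and a tuple $H$ of $(n-m)\times m$ matrices, a Schur complement gives
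\[
 \varrho\begin{pmatrix}X&0\\\zeta H&0\end{pmatrix}=-|\zeta|^2\langle R\lambda(H)v_1,\lambda(H)v_1\rangle+O(|\zeta|^3).
\]
The domain $\Om(n)$ is pseudoconvex, being biholomorphic to a convex domain. So the Levi condition gives $\langle R\lambda(H)v_1,\lambda(H)v_1\rangle\ge0$. Since $v_1$ is full, $\lambda(H)v_1$ is arbitrary, and $R\succeq0$. The upper right corner and $v_2$ give $R_*\succeq0$ in the same way.
\end{proof}

Factor $R=V^*V$ and $R_*=WW^*$, where $V$ is $a\times d_1$ and onto, and $W$ is $d_2\times b$ and one-one. Define the $a\times b$ matrix function
\[
 \delta(x)=V\lambda(x)(I+G\lambda(x))^{-1}W.
\]
Then $\delta(0)=0$ and $N=V^*\delta W^*-G^*$. Equation \eqref{eq:det} becomes
\begin{equation}\label{eq:detdelta}
 \det L(X,X^*)=|\det(I+G\lambda(X))|^2\,\det\big(I-\delta(X)^*\delta(X)\big).
\end{equation}

\begin{lemma}\label{lem:contractive}
At every point $X$ of every level of $\Om$, the matrix $I+G\lambda(X)$ is invertible and $\|\delta(X)\|<1$.
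\end{lemma}

\begin{proof}
Remove from $\Om(m)$ the complex hypersurface $\det(I+G\lambda)=0$. What remains is connected and contains $0$, so $\|\delta\|<1$ there by \eqref{eq:detdelta}. Hence $0<\det L\le|\det(I+G\lambda)|^2$ on this dense subset of $\Om(m)$. By continuity the second inequality holds on all of $\Om(m)$, where $\det L>0$. So nothing was removed.
\end{proof}

When the point $X$ is understood, we write $\dot H$ for the derivative of $\delta$ at $X$ in the direction $H$. Thus
\begin{equation}\label{eq:deriv}
 \dot H=\alpha(X)\lambda(H)\beta(X),\qquad \alpha=V(I+\lambda G)^{-1},\quad \beta=(I+G\lambda)^{-1}W.
\end{equation}
The matrix $\alpha(X)$ is onto and $\beta(X)$ is one-one. By Lemma \ref{lem:irr}, the columns of $\alpha$ are linearly independent, as are the rows of $\beta$ and hence the rows of $\delta=V\lambda\beta$. If a vector $u$ and a row vector $w$ are $X$-generic, then $\beta(X)u$ and $w\alpha(X)$ are full. Therefore
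\begin{equation}\label{eq:onto}
 H\mapsto\dot Hu\quad\text{and}\quad H\mapsto w\dot H\quad\text{are onto.}
\end{equation}

If $s$ and $t$ are $X$-generic, then so are
\begin{equation}\label{eq:uw}
 u=W^*s,\qquad w=tV^*.
\end{equation}
At a regular boundary point $X$, equation \eqref{eq:detdelta} shows that the largest singular value of $\delta(X)$ is $1$ and is simple. There \eqref{eq:st} gives $\delta^*\delta u=u$ and $w\delta\delta^*=w$. So $u$ and $w$ are the corresponding singular vectors.

\section{The Hessian at the Boundary}\label{sec:boundary}
In this section and the next, fix a large convexifiable $n$ and a normalized convex realization $f:\Om(n)\to\cC$. The Hessian of $\delta$ in the coordinates $z=f(X)$ is the symmetric bilinear map
\[
 Q_X[H,K]=(\delta\circ f^{-1})''(f(X))\big[f'(X)H,\,f'(X)K\big].
\]
Convexity of $\cC$ enters through the holomorphic midpoint map
\[
 \mu:\Om(n)\times\Om(n)\to\Om(n),\qquad \mu(X,X')=f^{-1}\Big(\frac{f(X)+f(X')}2\Big).
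\]
The mixed second derivative of $\delta\circ\mu$ at $(X,X)$, once in each argument, is $\frac14Q_X$.

\subsection{Directions along the faces}
For a vector $u$ and a row vector $w$, let
\[
 T(X,u,w)=\{H\in M_n^g:\ \dot Hu=0,\ w\dot H=0\}.
\]
For $D=E$ or $D=E^*$, let $\cJ(D)$ be the space of pairs of square matrices $(\sigma,\tau)$ with $\sigma D_j=D_j\tau$ for all $j$. Since $\sigma$ determines $\tau$, we have $\dim\cJ(D)\le d^2$.

\begin{lemma}\label{lem:interp}
Let $v$ be a full vector and $v'$ a full row vector. A row vector $\eta$ and a vector $\xi$ satisfy
\[
 \eta\La_D(H)v=v'\La_D(H)\xi\qquad\text{for all }H\in M_n^g
\]
if and only if $(\eta,\xi)=(v'\sigma,\tau v)$ for some $(\sigma,\tau)\in\cJ(D)$. This pair is unique.
\end{lemma}

\begin{proof}
Arrange the components of $v,\xi$ as the columns of matrices $\mathbf v,\boldsymbol\xi$, and those of $v',\eta$ as the rows of matrices $\mathbf v',\boldsymbol\eta$. The identity says $\mathbf vD_j^T\boldsymbol\eta=\boldsymbol\xi D_j^T\mathbf v'$ for all $j$. Here $\mathbf v$ is one-one and $\mathbf v'$ is onto. The $D_j^T$ have spanning ranges and no common kernel. Hence the range of $\boldsymbol\xi$ lies in that of $\mathbf v$, and $\ker\mathbf v'\subseteq\ker\boldsymbol\eta$. So $\boldsymbol\xi=\mathbf v\tau^T$ and $\boldsymbol\eta=\sigma^T\mathbf v'$ for unique $\sigma,\tau$. Cancelling $\mathbf v$ and $\mathbf v'$ gives $\sigma D_j=D_j\tau$. The converse is clear.
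\end{proof}

\begin{lemma}\label{lem:constrank}
The dimension of $T(X,u,w)$ is the same for all $(X,u,w)$ with $u$ and $w$ $X$-generic.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:interp} with $D=E$, $v=\beta(X)u$ and $v'=w\alpha(X)$. By \eqref{eq:deriv}, the annihilator of the range of $H\mapsto(\dot Hu,w\dot H)$ is isomorphic to the space of those $(\sigma,\tau)\in\cJ(E)$ for which $\tau\beta(X)u$ lies in the range of $\beta(X)$ and $w\alpha(X)\sigma$ lies in the row space of $\alpha(X)$.

Let $W_\perp$ be a matrix whose kernel is the range of $W$. The first condition says that $W_\perp(I+G\lambda)\tau\beta$, evaluated at $X$, annihilates $u$. This function has entries in $\cE$ and $u$ is $X$-generic, so the condition holds exactly when the function is identically zero. Hence it does not depend on $(X,u)$. The second condition is symmetric.
\end{proof}

\subsection{A rescaling argument}

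\begin{prop}\label{prop:boundary}
Let $X^0$ be a regular boundary point and $u$ a unit vector with $\|\delta(X^0)u\|=1$. Put $w=(\delta(X^0)u)^*$ and $\ell(X)=1-w\delta(X)u$. Let $(X,\tilde u,\tilde w,H,H')$ run through a sequence such that
\begin{enumerate}[\rm(a)]
\item $X\in\Om(n)$, $\epsilon:=\|X-X^0\|\to0$, and $\liminf\re\ell(X)/\epsilon>0$;
\item $\tilde u-u=O(\epsilon)$ and $\tilde w-w=O(\epsilon)$; and
\item $H,H'\in T(X,\tilde u,\tilde w)$ are bounded.
\end{enumerate}
Then, for each fixed $K\in M_n^g$,
\[
 Q_X[H,H']\tilde u\to0\qquad\text{and}\qquad \tilde w\,Q_X[H,K]\,\tilde u\to0.
\]
\end{prop}

\begin{proof}
It suffices to show that every subsequence has a further subsequence along which the conclusion holds.

\emph{Step 1: coordinates.} Write $\delta$ as a $2\times2$ block matrix by splitting off $\C u$ from its domain and $\C w^*$ from its range. The upper left entry is $1-\ell$. Let $\gamma$ denote the pair of off-diagonal blocks. Then $\ell$ and $\gamma$ vanish at $X^0$, and near $X^0$ the norm of the lower right block is bounded by a constant less than $1$.

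By \eqref{eq:onto}, $d\ell\ne0$. By Lemma \ref{lem:constrank}, the map $(\ell,\gamma)$ has constant rank near $X^0$. So there are holomorphic coordinates $(\ell,\xi,\eta)$ centered at $X^0$, with $\xi$ consisting of some entries of $\gamma$, in which $\gamma$ is a function of $(\ell,\xi)$ alone. In particular $\|\gamma\|=O(|\ell|+\|\xi\|)$.

Near $X^0$ we have $\Om(n)=\{\|\delta\|<1\}$. Bound $\|\delta\|$ by the norm of the $2\times2$ matrix of norms of its blocks. This gives a constant $C$ such that every point near $X^0$ with $\re\ell>C(|\ell|^2+\|\xi\|^2)$ belongs to $\Om(n)$. For a small fixed $r>0$, let
\[
 \mathcal M=\{(\zeta,\xi,\eta):\ \re\zeta>C\|\xi\|^2,\ \|\eta\|<r\}.
\]
Let $\phi_\epsilon(\zeta,\xi,\eta)$ be the point with coordinates $(\epsilon\zeta,\sqrt\epsilon\,\xi,\eta)$. For small $\epsilon$, the map $\phi_\epsilon$ takes any given compact subset of $\mathcal M$ into $\Om(n)$. By (a), along a subsequence,
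\[
 \mathbf p_\epsilon:=\phi_\epsilon^{-1}(X)\to(\zeta_0,0,0),\qquad \re\zeta_0>0.
\]

\emph{Step 2: estimates.} For $\mathbf p=(\zeta,\xi,\eta)$ and $\mathbf p'=(\zeta',\xi',\eta')$ in $\mathcal M$, let
\[
 D_\epsilon(\mathbf p,\mathbf p')=\delta\big(\mu(\phi_\epsilon(\mathbf p),\phi_\epsilon(\mathbf p'))\big),\qquad
 \chi_\epsilon=\epsilon^{-1}(1-wD_\epsilon u).
\]
Since $D_\epsilon$ is a strict contraction, $\re\chi_\epsilon>0$. Also $\chi_\epsilon(\mathbf p,\mathbf p)=\zeta$. Hence the $\chi_\epsilon$ are locally bounded, and we may assume $\chi_\epsilon\to\chi$ locally uniformly on $\mathcal M\times\mathcal M$. The squared norm of each off-diagonal block of $D_\epsilon$ is at most $1-|1-\epsilon\chi_\epsilon|^2$, which is locally $O(\epsilon)$.

For a tangent vector $J$ at $X$, write $\hat J=\phi_\epsilon'(\mathbf p_\epsilon)^{-1}J$. If $\hat J$ and $\hat J'$ are bounded, then Cauchy's estimates show that $Q=Q_X[J,J']$ satisfies
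\begin{equation}\label{eq:cauchy}
 Q=O(1),\qquad Qu=O(\sqrt\epsilon),\qquad wQ=O(\sqrt\epsilon),\qquad
 wQu=-4\epsilon\,\partial\partial'\chi_\epsilon[\hat J,\hat J'].
\end{equation}
Here $\partial\partial'$ denotes the mixed derivative at $(\mathbf p_\epsilon,\mathbf p_\epsilon)$.

By (b) and (c), $\dot Hu$ and $w\dot H$ are $O(\epsilon)$, and $w\dot Hu=(w-\tilde w)\dot H(u-\tilde u)=O(\epsilon^2)$. Consequently
\[
 \hat H=\big(O(\epsilon),O(\sqrt\epsilon),O(1)\big),\qquad
 \widehat{\epsilon K}=\big(O(1),O(\sqrt\epsilon),O(\epsilon)\big),
\]
and $\hat H'$ behaves like $\hat H$. Now \eqref{eq:cauchy} gives $Q_X[H,H']\tilde u=O(\sqrt\epsilon)$, which is the first assertion. Applied to $H$ and $\epsilon K$, it gives
\[
 \tilde wQ_X[H,K]\tilde u=-4\,\partial\partial'\chi_\epsilon[\hat H,\widehat{\epsilon K}]+O(\sqrt\epsilon).
\]
It remains to show that $\partial_\eta\partial_{\zeta'}\chi=0$ at the point $\mathbf p=\mathbf p'=(\zeta_0,0,0)$.

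\emph{Step 3: the Schwarz lemma.} Set $\xi=\xi'=0$, and identify the right half plane with the unit disc so that $\zeta_0$ goes to $0$. For each $(\eta,\eta')$, the function $\chi$ becomes a map from the bidisc to the disc. Let $a_0$ be its value and $a_1,a_2$ its partial derivatives at the origin. These are holomorphic in $(\eta,\eta')$, and the Schwarz--Pick lemma gives
\[
 |a_1|+|a_2|\le1-|a_0|^2.
\]
When $\eta=\eta'$, the map is the identity on the diagonal, so $a_1+a_2=1$. By the maximum principle, $a_1+a_2=1$ for all $(\eta,\eta')$. It follows that $a_0=0$ and $a_2\in[0,1]$. Being real and holomorphic, $a_2$ is constant. Since $a_0=0$, we have $a_2=\partial_{\zeta'}\chi$ at $\zeta=\zeta'=\zeta_0$, and the proof is complete.
\end{proof}

\subsection{Continuation to the interior}
A pair $(s,t)$ is \df{compatible} at $X$ if $s$ and $t$ are $X$-generic and
\begin{equation}\label{eq:compat}
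 t\big(N(X)\sigma-\tau N(X)\big)s=0\qquad\text{for all }(\sigma,\tau)\in\cJ(E^*).
\end{equation}
If one of $s,t$ is fixed, then \eqref{eq:compat} imposes at most $d^2$ linear conditions on the other.

\begin{prop}\label{prop:interior}
There is a nonempty open ball $\mathcal O\subseteq\Om(n)$ of ample tuples with the following property. If $X\in\mathcal O$, the pair $(s,t)$ is compatible at $X$, and $u,w$ are given by \eqref{eq:uw}, then
\begin{equation}\label{eq:star}
 Q_X[H,H']u=0,\qquad wQ_X[H,K]u=0
\end{equation}
for all $H,H'\in T(X,u,w)$ and all $K\in M_n^g$.
\end{prop}

\begin{proof}
Near a regular boundary point, choose a real analytic parametrization $X(\theta)$ of $\partial\Om(n)$, with $\theta\in\R^{2\nu-1}$, such that $i\,\partial X/\partial\theta_1$ points strictly into $\Om(n)$. The map $\theta\mapsto(X(\theta),X(\theta)^*)$ extends to a holomorphic chart $(X(\theta),Y(\theta))$ of $\cZ_n$ consisting of regular points. In this chart choose holomorphic solutions $s(\theta),t(\theta)$ of \eqref{eq:st}, and define $u(\theta),w(\theta)$ by \eqref{eq:uw}. By Lemma \ref{lem:constrank}, the spaces $T(X(\theta),u(\theta),w(\theta))$ have a local holomorphic frame.

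Insert members of this frame for $H,H'$, and a constant $K$, in the left sides of \eqref{eq:star}. The resulting functions of $\theta$ are holomorphic wherever $X(\theta)\in\Om(n)$. Fix small real values of $\theta_2,\dots,\theta_{2\nu-1}$. Then $X(\theta)\in\Om(n)$ for $\theta_1$ in a small upper half disc. As $\theta_1$ tends nontangentially to a point of the diameter, the hypotheses of Proposition \ref{prop:boundary} hold, after multiplying $u$ and $w$ by constants. So our functions have nontangential limit zero along the diameter. By the Luzin--Privalov uniqueness theorem they vanish on the half disc.

The set $\C\times\R^{2\nu-2}$ is locally a uniqueness set for holomorphic functions. Hence \eqref{eq:star} holds on a nonempty Euclidean open set $\cZ'\subseteq\cZ_n$ of regular points with $X\in\Om(n)$. By condition (b) in the definition of regularity, the projection $(X,Y)\mapsto X$ is open on $\cZ'$. Choose a ball $\mathcal O$ in its image and fix $X\in\mathcal O$.

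For $X$-generic $s$, the map $r\mapsto r(X)s$ is injective on the space of functions $r=N\sigma-\tau N$. So the equations \eqref{eq:compat} in the unknown $t$ have constant rank. The set $\mathcal B$ of compatible pairs is thus a Zariski open subset of a vector bundle over the set of generic $s$. In particular it is a connected manifold.

If $s,t$ are $X$-generic, then $N(X)s$ and $tN(X)$ are full by Lemma \ref{lem:irr}. Lemma \ref{lem:interp}, with $D=E^*$, shows that the linear system \eqref{eq:st} can be solved for $Y$ exactly when \eqref{eq:compat} holds. It also shows that this system has constant rank. So the triples $(s,t,Y)$ with $(s,t)\in\mathcal B$ that satisfy \eqref{eq:st} form an affine bundle over $\mathcal B$. Those with $(X,Y)\in\cZ'$ form a nonempty open subset of this bundle. Therefore \eqref{eq:star} holds on a nonempty open subset of $\mathcal B$. The spaces $T(X,u,w)$ form a holomorphic vector bundle over $\mathcal B$ by Lemma \ref{lem:constrank}, and the identity theorem completes the proof.
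\end{proof}

\section{Convex Realizations are Cayley Transforms}\label{sec:cayley}

\subsection{Factoring the Hessian}
Fix $X\in\mathcal O$. Call $H\in M_n^g$ \df{small} if $\sum_j\rank H_j\le gd$. Then $\rank\dot H\le gd^2$. So Lemma \ref{lem:codim} applies to the common kernel of two such matrices $\dot H$, even after $d^2$ further linear conditions are imposed.

\begin{lemma}\label{lem:small}
For every vector $u$, the space $\{H:\dot Hu=0\}$ is spanned by small tuples. For every row vector $w$, so is the space $\{H:w\dot H=0\}$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection of $\C^n$ onto the span of the components of $\beta(X)u$. Its rank is at most $d$. Suppose $\dot Hu=0$. The tuple $H(I-\Pi)$ is a sum of tuples that annihilate the range of $\Pi$ and have a single nonzero entry, of rank one. Each of these lies in the given space. Hence so does the small tuple $H\Pi$. The second statement is symmetric.
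\end{proof}

\begin{lemma}\label{lem:divide}
Let $\cU\subseteq\C^b\otimes\C^n$ be a subspace of codimension at most $\kappa_0$. Let $\Gamma(K)$ be a linear map from $\cU$ to a fixed finite-dimensional space, depending linearly on $K\in M_n^g$. Suppose $\Gamma(K)u=0$ whenever $u\in\cU$ and $\dot Ku=0$. Then there is a unique matrix $\Theta$ such that $\Gamma(K)=\Theta\dot K$ on $\cU$ for all $K$. The analogous statement holds for row vectors.
\end{lemma}

\begin{proof}
For $X$-generic $u\in\cU$, \eqref{eq:onto} gives a unique $\Theta(u)$ with $\Gamma(K)u=\Theta(u)\dot Ku$ for all $K$. The function $\Theta(u)$ is holomorphic and homogeneous of degree zero. By Lemma \ref{lem:codim} it extends holomorphically to all of $\cU$, so it is constant.
\end{proof}

\begin{prop}\label{prop:factor}
For each $X\in\mathcal O$ there is a unique $bn\times an$ matrix $\Phi=\Phi(X)$ such that
\begin{equation}\label{eq:factor}
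 Q_X[H,K]=\dot H\Phi\dot K+\dot K\Phi\dot H\qquad(H,K\in M_n^g).
\end{equation}
It depends holomorphically on $X$.
\end{prop}

\begin{proof}
Write $Q=Q_X$.

\emph{Step 1.} Let $H,H'$ be small, and let $s$ be $X$-generic with $\dot HW^*s=\dot H'W^*s=0$. By Lemma \ref{lem:codim} there is a $t$ compatible with $s$ such that $tV^*\dot H=tV^*\dot H'=0$. Then \eqref{eq:star} gives $Q[H,H']W^*s=0$. Again by Lemma \ref{lem:codim}, these vectors $W^*s$ span $\ker\dot H\cap\ker\dot H'$. With Lemma \ref{lem:small} we conclude, for arbitrary $H,H'$ and $u$, that
\[
 \dot Hu=\dot H'u=0\quad\Longrightarrow\quad Q[H,H']u=0.
\]

\emph{Step 2.} For small $H$, Step 1 and Lemma \ref{lem:divide} give a unique matrix $\Theta(H)$ with
\begin{equation}\label{eq:theta}
 Q[H,K]=\Theta(H)\dot K\quad\text{on }\ker\dot H,\quad\text{for all }K.
\end{equation}
By uniqueness, $\Theta$ is homogeneous. By uniqueness on $\ker\dot H\cap\ker\dot H'$, we have $\Theta(H+H')=\Theta(H)+\Theta(H')$ whenever all three tuples are small. In particular, on tuples with a single nonzero entry of rank one, $\Theta$ is bilinear in the column and row factors of that entry. It follows that $\Theta$ agrees on small tuples with a linear map on $M_n^g$, which we also call $\Theta$.

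\emph{Step 3.} Let $H$ be small, and let $t$ be $X$-generic with $tV^*\dot H=0$. Choose $s$ compatible with $t$ such that $\dot HW^*s=0$. With $u,w$ as in \eqref{eq:uw}, the second identity in \eqref{eq:star} and \eqref{eq:theta} give $w\Theta(H)\dot Ku=0$ for all $K$. By \eqref{eq:onto}, $w\Theta(H)=0$. These $w$ span the left kernel of $\dot H$. By Lemma \ref{lem:small}, $w\dot H=0$ therefore implies $w\Theta(H)=0$ for all $H$ and $w$. The row version of Lemma \ref{lem:divide} gives $\Theta(H)=\dot H\Phi$ for some matrix $\Phi$.

\emph{Step 4.} Let $Q'[H,K]=Q[H,K]-\dot H\Phi\dot K-\dot K\Phi\dot H$. This matrix vanishes on $\ker\dot H$ for small $H$ by \eqref{eq:theta}, and hence for all $H$ by Lemma \ref{lem:small}. Lemma \ref{lem:divide} gives $Q'[H,K]=\Theta'(K)\dot H$ for some matrices $\Theta'(K)$. By symmetry, $\Theta'(K)\dot H=\Theta'(H)\dot K$. For small $H$, apply this identity to an $X$-generic $u\in\ker\dot H$. By \eqref{eq:onto}, $\Theta'(H)=0$. Small tuples span $M_n^g$, so $Q'=0$.

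\emph{Step 5.} Suppose the right side of \eqref{eq:factor} vanishes identically. For small $H$ and $X$-generic $u\in\ker\dot H$ we get $\dot H\Phi\dot Ku=0$ for all $K$, so $\dot H\Phi=0$. The matrices $\dot H$ have no common kernel by \eqref{eq:onto}, so $\Phi=0$. Thus $\Phi(X)$ is the solution of an injective linear system with holomorphic coefficients, and it is holomorphic.
\end{proof}

\subsection{A Riccati equation}

\begin{theorem}\label{thm:cayley}
There is a $bn\times an$ matrix $c$ such that $I+c\delta$ is invertible on $\Om(n)$ and
\begin{equation}\label{eq:cayley}
 \delta(X)(I+c\delta(X))^{-1}=\delta'(0)[f(X)]\qquad(X\in\Om(n)).
\end{equation}
Moreover, $\|c\|\le1$.
\end{theorem}

\begin{proof}
Regard $\delta$ and $\Phi$ as functions of $z=f(X)$. Let $H,K,J$ be constant directions in these coordinates, and let $\dot H,\dot K,\dot J$ be the corresponding derivatives of $\delta$. Then \eqref{eq:factor} reads $\delta''[H,K]=\dot H\Phi\dot K+\dot K\Phi\dot H$ on $f(\mathcal O)$. Differentiating once more gives
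\[
 \delta'''[H,K,J]=\sum\dot H\Phi\dot K\Phi\dot J+\dot H\Psi[J]\dot K+\dot K\Psi[J]\dot H,
 \qquad \Psi[J]=\Phi'[J]+\Phi\dot J\Phi,
\]
where the sum is over the six orderings of $H,K,J$. Symmetry of third derivatives yields
\[
 \dot H\Psi[J]\dot K+\dot K\Psi[J]\dot H=\dot H\Psi[K]\dot J+\dot J\Psi[K]\dot H.
\]
At a given point, take $H$ and $K$ to be images under $f'(X)$ of small tuples. Apply the identity to an $X$-generic $u\in\ker\dot H\cap\ker\dot K$. We get $\dot H\Psi[K]\dot Ju=0$ for all $J$. As in Step 5 above, it follows that $\Psi=0$. Thus, on $f(\mathcal O)$,
\begin{equation}\label{eq:riccati}
 \delta''[H,K]=\dot H\Phi\dot K+\dot K\Phi\dot H,\qquad \Phi'[J]=-\Phi\dot J\Phi.
\end{equation}

Fix $z_0\in f(\mathcal O)$, and put $\Phi_0=\Phi(z_0)$ and $\Delta=\delta-\delta(z_0)$. By uniqueness for ordinary differential equations, $\Phi=\Phi_0(I+\Delta\Phi_0)^{-1}$ near $z_0$. The function $Z=\Delta(I+\Phi_0\Delta)^{-1}$ satisfies
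\[
 Z''[H,K]=(I+\Delta\Phi_0)^{-1}\big(\delta''[H,K]-\dot H\Phi\dot K-\dot K\Phi\dot H\big)(I+\Phi_0\Delta)^{-1}=0.
\]
So $Z$ extends to an affine function of $z$. The identity $(I-\Phi_0Z)(I+\Phi_0\Delta)=I$ persists on all of $\cC$. Hence $I+\Phi_0\Delta$ is invertible on $\cC$, the function $\Phi$ extends holomorphically to $\cC$, and \eqref{eq:riccati} holds there. Repeating the argument with $z_0=0$ gives \eqref{eq:cayley} with $c=\Phi(0)$.

It remains to prove $\|c\|\le1$. By \eqref{eq:cayley}, for vectors $u$ and $y$,
\begin{equation}\label{eq:graph}
 y=\delta(X)u\quad\Longleftrightarrow\quad y=\delta'(0)[f(X)]\,(u+cy).
\end{equation}
For a vector $v\in\C^{b+a}\otimes\C^n$, let $\Gram(v)$ be the Gram matrix of its components. Two vectors with the same Gram matrix differ by $I\otimes\mathsf U$ for some unitary $\mathsf U\in M_n$.

Let $X^0$ be a regular boundary point and let $u$ satisfy $\|\delta(X^0)u\|=\|u\|=1$. The rows of $\binom I\delta$ are linearly independent and $u$ is $X^0$-generic. Hence $\Gram(u,\delta(X^0)u)\succ0$. Let $\xi\in\C^a\otimes\C^n$ have small norm, and put $v=(-c\xi,\xi)$. For $X\in\Om(n)$ close to $X^0$, the matrix $\Gram(u,\delta(X)u)-\Gram(v)$ is positive definite. Since $n\ge2(a+b)$, it is the Gram matrix of a vector $\pi=(\pi_1,\pi_2)$ whose components are orthogonal to those of $v$.

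Both $\pi+v$ and $\pi-v$ have the same Gram matrix as $(u,\delta(X)u)$. So they lie in the graphs of $\delta(X_+)$ and $\delta(X_-)$, respectively, for unitary conjugates $X_\pm\in\Om(n)$ of $X$. For both of these vectors, the expression $u+cy$ in \eqref{eq:graph} takes the value $\pi_1+c\pi_2$. Averaging the two instances of \eqref{eq:graph} gives $\pi_2=\delta(\mu(X_+,X_-))\pi_1$. Therefore
\[
 \|\delta(X)u\|^2-\|\xi\|^2=\|\pi_2\|^2\le\|\pi_1\|^2=1-\|c\xi\|^2.
\]
Letting $X\to X^0$ gives $\|c\xi\|\le\|\xi\|$.
\end{proof}

\section{Proofs of the Main Theorems}\label{sec:proofs}
We now use all the pencils $L_i$ together. Let $\delta=\bigoplus_i\delta_i$. This is the function in \eqref{eq:deltaseries}. Let $\sF=\Span\{F_1,\dots,F_g\}$. For a large convexifiable $n$ and a normalized convex realization $f:\Om(n)\to\cC$, Theorem \ref{thm:cayley} provides a contraction $c=\bigoplus_ic_i$ with
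\begin{equation}\label{eq:cayleyall}
 \La_F(f)=\delta(I+c\delta)^{-1}\quad\text{on }\Om(n).
\end{equation}

\subsection{The image of a convex realization}
Let $\cC_c$ be the set of $z\in M_n^g$ for which $Z=\La_F(z)$ satisfies $(I-cZ)^*(I-cZ)\succ Z^*Z$. Equivalently, $I-cZ$ is invertible and $\|Z(I-cZ)^{-1}\|<1$. By a Schur complement, this is also equivalent to the LMI
\begin{equation}\label{eq:lmi}
 \begin{pmatrix}I-cZ-Z^*c^*&Z^*(I-c^*c)^{1/2}\\(I-c^*c)^{1/2}Z&I\end{pmatrix}\succ0.
\end{equation}
Equation \eqref{eq:cayleyall} gives $\delta=Z(I-cZ)^{-1}$ at $z=f(X)$, so $\cC\subseteq\cC_c$.

\begin{prop}\label{prop:image}
With this notation,
\begin{enumerate}[\rm(1)]
\item $\cC=\cC_c$;
\item $F_1,\dots,F_g$ are linearly independent; and
\item for every $m$, $\|\delta(X)\|\to1$ as $X\in\Om(m)$ tends to $\partial\Om(m)$.
\end{enumerate}
\end{prop}

\begin{proof}
The polynomial $h=\prod_i\det(I+G_i\lambda_i)$ has no zeros on $\Om(n)$, by Lemma \ref{lem:contractive}. Suppose $z\in\cC$ tends to a point of $\cC_c\cap\partial\cC$. Then $X=f^{-1}(z)$ approaches $\partial\Om(n)$, so $\prod_i\det L_i(X,X^*)\to0$. Meanwhile $\delta(X)$ tends to a strict contraction. By \eqref{eq:detdelta}, $h(X)\to0$.

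Thus $h\circ f^{-1}$, extended by zero, is continuous on $\cC_c$. By Rad\'o's theorem \cite[Section 15.1]{Rud80}, it is holomorphic there. If the convex open sets $\cC$ and $\cC_c$ were different, this function would vanish on an open set and hence identically. This proves (1). Item (2) follows because $\cC$ contains no complex line.

For (3), take $n$ large and convexifiable with $n\geq m$. Suppose $\|\delta(X)\|\le r<1$ along a sequence in $\Om(m)$ converging to a boundary point. By \eqref{eq:cayleyall} and (2), the points $f(X\oplus0)$ stay in a compact subset of $\cC_c=\cC$. So $X\oplus0$ stays in a compact subset of $\Om(n)$. This is impossible, since some $\det L_i$ vanishes at the limit.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:find}}\label{ss:proofmain}

\begin{lemma}\label{lem:polar}
Let $n\ge2$, let $\mathscr G$ be a subspace of $M_{a\times b}$, and let $T_{jk}\in M_{a\times b}\otimes M_n$. If
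\[
 \sum_{j,k}(I\otimes H_j)T_{jk}(I\otimes H_k)\in\mathscr G\otimes M_n\qquad\text{for all }H\in M_n^g,
\]
then each $T_{jk}$ lies in $\mathscr G\otimes M_n$.
\end{lemma}

\begin{proof}
Applying linear functionals that vanish on $\mathscr G$ reduces the claim to the case $a=b=1$, $\mathscr G=0$. Polarize, and use two tuples whose only nonzero entries are $uv^*$ in position $j$ and $u'v'^*$ in position $k$, respectively. Then
\[
 (v^*T_{jk}u')\,uv'^*+(v'^*T_{kj}u)\,u'v^*=0.
\]
Taking $u$ independent of $u'$ gives $v^*T_{jk}u'=0$.
\end{proof}

The implications (iii)$\Rightarrow$(ii)$\Rightarrow$(i) in Theorem \ref{thm:main} are clear. Assume (i), and let $n,f,c$ be as in \eqref{eq:cayleyall}. The quadratic terms of \eqref{eq:cayleyall} and Lemma \ref{lem:polar} give
\begin{equation}\label{eq:second}
 F_jcF_k-F_{jk}\otimes I_n\in\sF\otimes M_n.
\end{equation}
The normalized partial trace of $c$ over $M_n$ is a contraction, and by \eqref{eq:second} it solves \eqref{eq:sdp}.

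Now let $c_0$ be any solution of \eqref{eq:sdp}. The free rational function $\psi=\delta(I+c_0\delta)^{-1}$ is defined on all of $\Om$. For every $n,f,c$ as above, \eqref{eq:sdp} and \eqref{eq:second} give $F_j(c_0-c)F_k\in\sF\otimes M_n$. Since $F$ is linearly independent, the formula
\begin{equation}\label{eq:product}
 \La_F(H\cdot K)=\La_F(H)(c_0-c)\La_F(K)
\end{equation}
defines an associative product on $M_n^g$. Near $0$ in $\Om(n)$, with $Z=\La_F(f)$,
\begin{equation}\label{eq:psi}
 \psi=Z\big(I+(c_0-c)Z\big)^{-1},\qquad Z=\psi\big(I-(c_0-c)\psi\big)^{-1}.
\end{equation}
Expanding the first identity in a geometric series shows that $\psi$ takes values in $\sF\otimes M_n$ near $0$, and hence on all of $\Om(n)$. This holds for arbitrarily large $n$, and so, by direct sums, at every level. Therefore $\psi=\La_F(\varphi)$ for a free rational map $\varphi$ defined on $\Om$.

Let $B$ be as in \eqref{eq:phiB}. Then $L_B\succ0$ is the inequality \eqref{eq:lmi} with $c_0$ in place of $c$. So $\varphi$ maps $\Om(m)$ into $\cP_B(m)$ for every $m$, and it is proper by Proposition \ref{prop:image}(3). A proper holomorphic map between domains of the same dimension is onto and has finite fibers \cite[Section 15.1]{Rud80}.

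To see that $\varphi$ is bianalytic, we use an argument from \cite{HKM11}. Suppose $X,X'\in\Om$ and $\varphi(X)\Gamma=\Gamma\varphi(X')$. For small $\zeta$, the tuple
\[
 \begin{pmatrix}X&\zeta(X\Gamma-\Gamma X')\\0&X'\end{pmatrix}
\]
lies in $\Om$ and is similar to $X\oplus X'$. The same similarity shows that $\varphi$ maps it to $\varphi(X)\oplus\varphi(X')$. Since the fibers are finite, $X\Gamma=\Gamma X'$. The case $\Gamma=I$ shows that $\varphi$ is one-one, and the general case shows that its inverse is free. This proves (iii).

Finally, the second identity in \eqref{eq:psi} says that $f=p\circ\varphi$, where $p$ is the convexotonic map of the product \eqref{eq:product}. The image of $f$ is given by the LMI \eqref{eq:lmi}, by Proposition \ref{prop:image}(1). \qed

\subsection{Proof of Theorem \ref{thm:spec} and Corollary \ref{cor:free}}\label{ss:proofspec}

\begin{proof}[Proof of Theorem \ref{thm:spec}]
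Boundedness implies that $A$ is linearly independent. Suppose $U$ is a contraction satisfying \eqref{eq:module}. Consider the convex domains
\[
 \{Y\in M_{dn}:I+Y+Y^*\succ0\}\quad\text{and}\quad\{Z\in M_{dn}:(I+UZ)^*(I+UZ)\succ Z^*Z\}.
\]
The maps $Y\mapsto Y(I+Y)^{-1}$ and $Z\mapsto Z(I+UZ)^{-1}$ identify them with the open unit ball of $M_{dn}$. The resulting biholomorphism between them is
\[
 Z=Y(I-(U-I)Y)^{-1},\qquad Y=Z(I+(U-I)Z)^{-1}.
\]
By \eqref{eq:module}, a series expansion and the identity theorem, both of these maps preserve the subspace $\La_A(M_n^g)$. So \eqref{eq:specf} defines a normalized convex realization with the stated image, and it is convexotonic.

Conversely, let $f$ be a normalized convex realization of $\cP_A(n)$, with $n$ large. Up to unitary equivalence, $A=\bigoplus A^i$ with each $L_{A^i}$ irreducible, and by minimality none of these pencils is redundant. So in Section \ref{sec:model} we may take $L_i=L_{A^i}$ and $S=I$. Then $R$, $R_*$, $V$ and $W$ are identity matrices, and $G=\iota_*^*\iota$. For each $i$, Theorem \ref{thm:cayley} reads
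\[
 \lambda(f)=\lambda\big(I+(G+c_i)\lambda\big)^{-1}.
\]
Multiply by $\iota$ on the left and by $\iota_*^*$ on the right. This gives \eqref{eq:specf}, where $U$ is the direct sum of the contractions $-\iota_*c_i\iota^*$. The quadratic term of \eqref{eq:specf} and Lemma \ref{lem:polar} give \eqref{eq:module}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:free}]
For each large $n$, Theorem \ref{thm:spec} represents $f$ at level $n$ by a contraction $U_n$. Since $f$ is free, the quadratic term of $\La_A(f)$ has the form $\sum T_{jk}x_jx_k$, with $T_{jk}$ in the span of $A$ and independent of $n$ \cite[Chapter 7]{KVV14}. By Lemma \ref{lem:polar},
\[
 A_j(U_n-I)A_k=T_{jk}\otimes I_n.
\]
Let $U\in M_d$ be the normalized partial trace of one $U_n$. Then $A_j(U-I)A_k=T_{jk}$, so $U\otimes I_n$ may replace $U_n$ in \eqref{eq:specf} for every large $n$. By direct sums, \eqref{eq:specf} holds with this $U$ at every level. Now take
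\[
 \hat U=\begin{pmatrix}U&(I-UU^*)^{1/2}\\(I-U^*U)^{1/2}&-U^*\end{pmatrix}.
\]
Then $\hat U$ is unitary and $\hat A_k(\hat U-I)\hat A_j=T_{kj}\oplus0$, which defines $\Xi$. A Schur complement identifies the image of $f$ with $\cP_{\hat U\hat A}$.
\end{proof}

\section{An Example}\label{sec:example}
Let $g=1$, and let $\Om$ be defined by the three inequalities
\[
 X^*X\prec I,\qquad (X-I)^*(X-I)\succ\tfrac14I,\qquad (X+I)^*(X+I)\succ\tfrac14I.
\]
The first level is the unit disc with two disjoint bites removed. It is simply connected, so the Riemann mapping theorem gives it many convex realizations. We claim that only finitely many levels of $\Om$ have one.

The three inequalities linearize to the hermitian pencils
\[
 \begin{pmatrix}1&x^*\\x&1\end{pmatrix},\qquad
 \begin{pmatrix}\frac34-x-x^*&x^*\\x&-1\end{pmatrix},\qquad
 \begin{pmatrix}\frac34+x+x^*&x^*\\x&-1\end{pmatrix}.
\]
The associated monic pencils are irreducible, and none is redundant, even at level one. In each case $A$ has rank one and $R,R_*>0$. So each $\delta_i$ is a scalar M\"obius function. By \eqref{eq:detdelta}, the set $\{|\delta_i|<1\}$ is the region of the Riemann sphere defined by the $i$th inequality.

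Suppose infinitely many levels were convexifiable. The partial trace in Subsection \ref{ss:proofmain} gives a diagonal solution $c_0$ of \eqref{eq:sdp}, with entries $c_{0,i}$ of modulus at most one. Then $\varphi$ is a nonzero multiple of $\delta_i/(1+c_{0,i}\delta_i)$ for each $i$. So $\varphi$ is a M\"obius function whose pole lies in each of the sets $\{|\delta_i|\ge1\}$. Two of these sets are the disjoint discs $|x\pm1|\le\frac12$, a contradiction.

If the third inequality is dropped, the obstruction disappears. The M\"obius function $\varphi(x)=x(1-\frac45x)^{-1}$ has its pole in both remaining sets $\{|\delta_i|\ge1\}$, and it convexifies every level.

\end{document}
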